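# Nilpotent orbits and unitarity: a criterion for real semisimple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a real semisimple Lie group and $\pi$ an irreducible Hermitian representation associated with a nilpotent orbit $\mathcal O$. We attach to the Hermitian form a closed set of real nilpotent orbits, which is empty exactly when $\pi$ is unitary. At a maximal orbit of this set, the centralizer acts on the transverse slice with real rank at most one. Rank one is detected by explicit inequalities on Jacquet exponents. For many orbits, including all those of $SL_n(\mathbb R)$ and all spherical orbits of complex groups, unitarity is therefore equivalent to these inequalities together with asymptotic positivity of the signature. When the boundary of $\mathcal O$ has higher rank, asymptotic positivity alone suffices.

2020 Mathematics Subject Classification: 22E46, 22E45, 17B08.

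## 0. Introduction.

Let $G$ be a connected real semisimple Lie group with finite centre, linear or not, and let $\pi$ be an irreducible admissible representation with annihilator $I\subset U(\mathfrak g_{\mathbb C})$. The variety of $I$ is the closure of one complex nilpotent orbit $\mathcal O$ [Jo], and $\pi$ is said to be associated with $\mathcal O$. The orbit method asks which representations associated with a given orbit are unitary. The existence of an invariant Hermitian form can be read from the Langlands classification. We therefore assume that a nonzero form $\langle\,,\rangle$ is given, and call $\pi$ unitary if this form is positive.

Many answers take the form of constructions. P. Torasso [To] treated minimal orbits, and H. Sabourin [Sa] extended his method to the spherical orbits of $\mathfrak{sl}_n(\mathbb R)$. J.-S. Li [Li] classified the low rank unitary representations of classical groups. For recent work on unipotent representations, see [DM], [Yu] and [AIMV].

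There are also two general tests: the algorithm of [ALTV], and the theorem of D. Davis and K. Vilonen [DV] in terms of the Hodge filtration. For $p$-adic $GL_n$, J. Bernstein [Be] gave a test of another kind: the highest derivative must be unitary, and the exponents of the other derivatives must satisfy linear inequalities. Our purpose is to find the counterpart of his criterion for real semisimple groups.

We use two conditions. Put $\dim\mathcal O=2d$, and let $K$ be a maximal compact subgroup. The sum of the $K$-types of $\pi$ of norm at most $R$ has dimension of order $R^d$. Let $n^-(R)$ be the negative index of the form on this sum. The first condition is
$$n^-(R)=O(R^{d-\varepsilon})\quad\text{for some }\varepsilon>0.\tag{S}$$

Next, let $H\neq0$ be hyperbolic, with centralizer $M$, and let $\mathfrak n$ be the sum of the positive eigenspaces of $\operatorname{ad}H$. Let $\sigma$ be an irreducible subquotient of the Jacquet module of $\pi$ along $\mathfrak n$. Then $H$ acts on $\sigma$ by a scalar $z_\sigma$, and $\sigma$ is associated with an orbit $\mathcal O_\sigma\subset\mathfrak m_{\mathbb C}$. The second condition is that, for all $H$ and $\sigma$,
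$$\operatorname{Re}z_\sigma\ \ge\ \tfrac12\operatorname{tr}\big(\operatorname{ad}H\mid[\mathfrak n_{\mathbb C},x]\big),\qquad x\in\mathcal O_\sigma.\tag{E}$$

For a real point $e$ of $\overline{\mathcal O}$, let $r(e)$ be the real rank with which its centralizer acts on the Slodowy slice in $\overline{\mathcal O}$ (Definition 2.1). We prove the following.

- Every unitary $\pi$ satisfies (E). The inequality is strict unless $H$ acts trivially on a component of the slice.
- If $r(e)\ge1$ at every real point of the boundary of $\mathcal O$, then **$\pi$ is unitary if and only if (S) and (E) hold**.
- If $r(e)\ge2$ at every such point, then **$\pi$ is unitary if and only if (S) holds**.
- For arbitrary $\mathcal O$, $\pi$ is unitary if and only if (E) holds and the form is microlocally positive along the orbits with $r(e)=0$.

There is no hypothesis on the infinitesimal character. We give no further test for positivity along boundary orbits with $r(e)=0$.

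For $x=0$, the strict form of (E) is the exponent bound of Howe and Moore [HM]. For principal $x$ in type $A$, it is that of Jacquet and Shalika [JS]. The third statement is related to B. Duchesne's rigidity theorem for forms of finite index in higher rank [Du].

Sections **1** and **2** collect the tools, which come from the calculus of P. Nelson and A. Venkatesh [NV] and from I. Losev's work on finite $W$-algebras. Section **3** defines the negative support of the form. In Section **4** we transport negative vectors along a hyperbolic subgroup and obtain an exponent; transport of localized vectors goes back to [MW]. Section **5** bounds exponents in the opposite direction, by an argument modelled on radial point estimates [Me]. Section **6** proves a version of the Mautner phenomenon on a slice. The main theorems are in Section **7**.

## 1. Microlocal calculus.

**1.1.** Representations of $G$ and of its Levi subgroups are Casselman–Wallach representations. On the space $V$ of $\pi$ we fix a $G$-continuous Hilbert norm, with Sobolev norms $\|\cdot\|_s$, $s\in\mathbb Z$. Morphisms have closed image, and any $G$-continuous norm is dominated by a Sobolev norm of any other ([Wa], [BK]). In particular, the form identifies distribution vectors with continuous functionals, with a finite loss of derivatives. We identify $\mathfrak g$ and its Levi subalgebras with their duals by the Killing form $\kappa$.

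A parameter $h$ runs through a sequence tending to $0$. A family $v=(v_h)$ is *moderate* if $\|v\|_{-s}=O(h^{-s})$ for some $s$. It is *negligible* if $\|v\|_s=O(h^\infty)$ for all $s$. For operators, $\equiv$ means that the difference is $O(h^\infty)$ between any two Sobolev spaces.

**1.2.** For $0\le\delta<1/2$, let $S_\delta$ consist of the families $a$ of functions on $\mathfrak g$, supported in a fixed compact set, with $\partial^\alpha a=O(h^{-\delta|\alpha|})$. A *bump* of radius $\varrho$ is a family $\varphi_h((\xi-\xi_h)/\varrho)$ with $\varphi_h$ bounded in $C_c^\infty$. Fix an even cut-off $\chi$, equal to $1$ near $0$, and put
$$\operatorname{Op}(a)=(2\pi h)^{-\dim\mathfrak g}\iint a(\xi)e^{-i\kappa(\xi,X)/h}\chi(X)\,\pi(\exp X)\,d\xi\,dX .$$
Its adjoint for the form is $\operatorname{Op}(\bar a)$.

We use the following rules ([NV], Part I). They are statements about convolution kernels near the identity, so they do not require unitarity.

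- **(C1)** $\operatorname{Op}(a)\operatorname{Op}(b)\equiv\operatorname{Op}(a\star b)$, where $a\star b$ is the asymptotic sum of $ab$ and of bidifferential terms in $h^{j(1-2\delta)}S_\delta$, $j\geq1$. The product is $\equiv\operatorname{Op}(b)$ if $a=1$ near $\operatorname{supp}b$. One factor may be a polynomial in the operators $\widehat X=(h/i)\pi(X)$, whose symbols are $\kappa(X,\cdot)$.
- **(C2)** The same holds for a product of operators $\operatorname{Op}^{L_i}(a_i)$ attached to subgroups whose Lie algebras span $\mathfrak g$. The leading term is $\prod a_i(\xi|_{\mathfrak l_i})$.
- **(C3)** $\pi(g)\operatorname{Op}(a)\pi(g)^{-1}\equiv\operatorname{Op}(a\circ\operatorname{Ad}g^{-1})$ if $\|\operatorname{Ad}g^{\pm1}\|=O(h^{-c})$ and $\delta+c<1/2$.
- **(C4)** Up to a negligible error, the kernel of $\operatorname{Op}(a)$ is supported in $|X|\le h^{1/2}$. Its mass is at most the $L^1$ norm of the Fourier transform of $a$. This norm is bounded on bumps and invariant under affine changes of variable. Moreover, $\|\operatorname{Op}(a)v\|_s\le Ch^{-A-s-s'}\|v\|_{-s'}$ for $s,s'\ge0$, with $A$ fixed.
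- **(C5)** If $a\in C_c^\infty$ equals $1$ near $0$, then $\|\operatorname{Op}(a)v-v\|_s\le Ch\|v\|_{s+1}$.

The estimates are uniform on bounded sets of symbols, so polynomially many negligible errors may be added. A family is *localized* in a set if it is $\operatorname{Op}(a)u$, with $u$ moderate and $a$ supported in that set.

**Lemma 1.1:** *Let $\theta_i$ be real bumps of radius $h^\delta$, with bounded overlap, such that $\sum\theta_i^2=1$ on a fixed neighbourhood of a compact set $Z$. There are symbols $\tilde\theta_i=\theta_i+O(h^{1-2\delta})$, supported in $\operatorname{supp}\theta_i$, such that every $v$ localized in $Z$ satisfies*
$$\langle v,v\rangle=\sum_i\langle\operatorname{Op}(\tilde\theta_i)v,\operatorname{Op}(\tilde\theta_i)v\rangle+O(h^\infty).$$

**Proof:** Near $Z$, the real symbol $\sum\theta_i\star\theta_i$ is $1+O(h^{1-2\delta})$. The binomial series gives its inverse $\star$-square root $1+b$. Cut $b$ off outside a neighbourhood of $Z$, and take $\tilde\theta_i=\theta_i+\theta_i\star b$. ∎

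**1.3.** The *microsupport* $MS(v)$ is the complement of the set of points near which all operators $\operatorname{Op}(a)$ make $v$ negligible. Similarly, $WF(\sigma)$ is the complement of the set of points near which $\operatorname{Op}(a)\equiv0$ on a representation $\sigma$ (compare [Ho]).

By (C1), $WF(\sigma)$ lies in the variety of the annihilator of $\sigma$. Tensoring with a finite-dimensional representation does not change it, since this only multiplies kernels by smooth matrix functions. In a short exact sequence, the set $WF$ of the middle term is the union of the other two. Indeed, an operator which is negligible on both ends has negligible square.

If $\sigma$ is irreducible, the leading term of its character at the identity is the Fourier transform of a nonzero combination of invariant measures on real orbits in $\mathcal O_\sigma$ [BV]. Negligible operators have negligible trace. Hence
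$$WF(\sigma)\cap\mathcal O_\sigma\ne\emptyset.\tag{1}$$

**Lemma 1.2:** *Let $\sigma$ be a representation of a Levi subgroup $M$, and let $e\in WF(\sigma)$. For a suitable sequence $h$, there is a family $y$ localized within $O(h^{2/5})$ of $e$, with $\|y\|\ge h^A$ for some $A$.*

**Proof:** Choose an $\mathfrak{sl}_2$-triple $(e,h_e,f)$ in $\mathfrak m$. Start with a non-negligible family localized near $e$. Cut it into bumps of radius $h^{9/20}$ and keep a non-negligible piece. Suppose its centre is within $O(h^\eta)$ of $e$, where initially $\eta=0$. After conjugation, the centre lies in $e+\mathfrak m^f$.

Apply $\exp(th_e)$, with $e^{2t}=h^{-c}$ and $c>0$ small, and take $h'=h^{1+c}$ as the new parameter. Supports are transformed by $e^{-2t}\operatorname{Ad}\exp(th_e)$. This map fixes $e$, contracts $\mathfrak m^f$ by a factor at most $h^c$, and distorts lengths by at most $h^{-Cc}$.

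Cut again, into bumps of radius $h'^{\,9/20}$. The exponent $\eta$ is replaced by
$$\min(\eta+c,\ 9/20-Cc)/(1+c).$$
For small $c$, it exceeds $2/5$ after finitely many steps. Finally, pass to a subsequence. ∎

## 2. Jacquet modules and transverse slices.

**2.1.** Let $H$ be hyperbolic, and let $\mathfrak g=\bar{\mathfrak n}\oplus\mathfrak m\oplus\mathfrak n$ be the decomposition by the sign of $\operatorname{ad}H$. The Jacquet module $J=V/\overline{\mathfrak nV}$ is a Casselman–Wallach representation of $M$. Let $J_z$ be the generalized $z$-eigenspace of $H$. For $x\in\mathfrak m_{\mathbb C}$, put
$$w(x,H)=\tfrac12\operatorname{tr}(\operatorname{ad}H\mid[\mathfrak n_{\mathbb C},x]).$$
This number does not increase when $x$ is replaced by a point of its $M_{\mathbb C}$-orbit closure.

**Lemma 2.1:** *Let $e\in\mathfrak m$, and suppose that $e\notin WF(J_z)$ whenever $\operatorname{Re}z\le R$. There are $s$, $C$ and a neighbourhood $U$ of $e$ in $\mathfrak g$ such that, for $u$ localized in $U$, $v\in V$ and $t\ge0$,*
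$$|\langle\pi(\exp(-tH))u,v\rangle|\le\big(Ce^{-Rt}\|u\|_s+O(h^\infty)e^{Ct}\big)\|v\|_s .$$

**Proof:** Call this coefficient $F_{u,v}(t)$. The centre of $U(\mathfrak m_{\mathbb C})$ is finite over that of $U(\mathfrak g_{\mathbb C})$. So some nonzero polynomial $p$ satisfies $p(H)=\sum X_iy_i$ modulo $I$, with $X_i\in\mathfrak n$ of weight $\alpha_i>0$. Thus
$$p(-d/dt)F_{u,v}=-\sum e^{-t\alpha_i}F_{y_iu,X_iv}.$$
Iteration gives the usual expansion ([Wa], 4.4 and 15.2)
$$F_{u,v}(t)=\sum_{\operatorname{Re}z\le R}e^{-tz}P_z(t;u,v)+O(e^{-Rt}\|u\|_s\|v\|_s),$$
where $P_z$ is polynomial in $t$ and continuous in $(u,v)$.

For $X\in\mathfrak n$ of weight $\alpha$, we have $F_{Xu,v}=-e^{-t\alpha}F_{u,Xv}$. By uniqueness of the expansion, $P_z$ depends only on the image of $u$ in the generalized $z$-eigenspace of $V/\overline{\mathfrak n^kV}$, for $k$ large. This eigenspace is filtered by quotients of modules $\mathfrak n^{\otimes i}\otimes J_{z'}$ with $\operatorname{Re}z'\le R$. So $\operatorname{Op}^M(b)$ is negligible on it, for some $b$ equal to $1$ near $e$. If $U$ is small, (C2) gives $\operatorname{Op}^M(b)u=u+O(h^\infty)$. ∎

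**2.2.** Let $e\in\overline{\mathcal O}\cap\mathfrak g$. Choose a real triple $(e,h_e,f)$, zero if $e=0$, and let $\mathfrak q\subset\mathfrak g$ be its centralizer. The variety
$$Z_e=\overline{\mathcal O}\cap(e+\mathfrak g_{\mathbb C}^f)$$
has pure dimension $\dim\mathcal O-\dim G\cdot e$, and $\mathfrak q$ acts on it.

**Definition 2.1:** *An element of $\mathfrak q$ is inert if it fixes pointwise an irreducible component of $Z_e$. We denote by $r(e)$ the largest dimension of an abelian subspace of hyperbolic elements of $\mathfrak q$ containing no nonzero inert element.*

In particular, $r(e)=0$ for $e\in\mathcal O$.

**2.3.** We recall Losev's results ([Lo1]; see [Lo2], §2, for this form). Let $U_\hbar$ be the homogenized enveloping algebra, with relations $XY-YX=\hbar^2[X,Y]$. Let $\mathfrak M$ be the maximal ideal generated by $\hbar$ and the elements $X-\kappa(e,X)$. The completion at $\mathfrak M$ has a $\mathfrak q$-equivariant decomposition
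$$U_\hbar^\wedge=\mathbf A_\hbar^\wedge\,\widehat\otimes\,\mathcal W_\hbar^\wedge .\tag{2}$$
Here $\mathcal W_\hbar$ is the Rees algebra of the finite $W$-algebra $\mathcal W$, and $\operatorname{gr}\mathcal W=\mathbb C[e+\mathfrak g_{\mathbb C}^f]$. The Weyl algebra $\mathbf A_\hbar^\wedge$ has generators $\iota(X)$, $X\in[\mathfrak g,f]$, congruent to $X-\kappa(e,X)$ modulo $\mathfrak M^2+(\hbar)$.

The closure of the Rees ideal $I_\hbar$ is $\mathbf A_\hbar^\wedge\widehat\otimes(I_\dagger)_\hbar^\wedge$, where $I_\dagger\subset\mathcal W$ is an ideal with variety $Z_e$. Conversely, an ideal $\mathcal I\subset\mathcal W$ defines an ideal $\mathcal I^\dagger\subset U(\mathfrak g_{\mathbb C})$, whose Rees ideal is $U_\hbar\cap(\mathbf A_\hbar^\wedge\widehat\otimes\mathcal I_\hbar^\wedge)$.

Skryabin's functor $\mathcal S$ sends a finitely generated $\mathcal W$-module $L$ to a finitely generated $\mathfrak g_{\mathbb C}$-module, and
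$$\operatorname{Ann}\mathcal S(L)=(\operatorname{Ann}L)^\dagger,\qquad \operatorname{GKdim}\mathcal S(L)=\operatorname{GKdim}L+\tfrac12\dim G\cdot e.\tag{3}$$

**Lemma 2.2:** *If $\mathcal I\supset I_\dagger$ and $\mathcal I^\dagger=I$, then the variety of $\mathcal I$ contains an irreducible component of $Z_e$.*

**Proof:** A product of minimal primes over $\mathcal I$ lies in $\mathcal I$, and $\mathcal I_1^\dagger\mathcal I_2^\dagger\subset(\mathcal I_1\mathcal I_2)^\dagger$. Since $I$ is prime, we may assume that $\mathcal I$ is prime. A prime ideal of $\mathcal W$ with a central character is primitive ([ES], appendix).

Apply the construction to $\mathfrak g\oplus\mathfrak g^{\rm op}$, whose $W$-algebra is $\mathcal W\otimes\mathcal W^{\rm op}$, and to $L=\mathcal W/\mathcal I$. By the Jacobson density theorem,
$$\operatorname{Ann}L=\mathcal I\otimes\mathcal W^{\rm op}+\mathcal W\otimes\mathcal I.$$
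This is also the annihilator of the exterior product of a faithful left and a faithful right $\mathcal W/\mathcal I$-module. The functor $\mathcal S$ commutes with exterior products. So (3) shows that $\operatorname{Ann}\mathcal S(L)$ is generated by the two copies of $I$.

Gabber's inequality states that $\operatorname{GKdim}(U/\operatorname{Ann}E)\le2\operatorname{GKdim}E$ for a finitely generated module $E$ over the enveloping algebra $U$ of an algebraic Lie algebra ([KL], Chapter 9). It gives
$$2\dim\mathcal O\le2\big(\operatorname{GKdim}(\mathcal W/\mathcal I)+\dim G\cdot e\big).$$
Thus the variety of $\mathcal I$ is a closed subset of $Z_e$ of full dimension. ∎

## 3. The negative support of the form.

**Definition 3.1:** *The form is positive at $\xi\in\mathfrak g$ if $\xi$ has a neighbourhood such that every family $v$ localized in it, along any sequence $h$, satisfies $\langle v,v\rangle\ge-O(h^\infty)$. The set of the other points is denoted by $\Sigma^-$.*

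The set $\Sigma^-$ is closed, $G$-invariant and contained in $\overline{\mathcal O}\cap\mathfrak g$. It is therefore a finite union of real nilpotent orbits. By Lemma 1.1, the inequality holds for families localized in any compact set disjoint from $\Sigma^-$. By (C5), positivity at $0$ implies positivity on $V$. Hence
$$\pi\text{ is unitary}\iff\Sigma^-=\emptyset .$$
If $e\in\Sigma^-$, then after rescaling and passing to a subsequence, every neighbourhood of $e$ carries a localized family with $\langle v,v\rangle\le-1$.

**Proposition 3.1:** *If $e\in\Sigma^-$, then*
$$\limsup_{R\to\infty}\frac{\log n^-(R)}{\log R}\ge\tfrac12\dim G\cdot e.$$
*In particular, (S) implies $\Sigma^-\cap\mathcal O=\emptyset$.*

**Proof:** Fix $\delta<1/2$ and put $k=\dim G\cdot e$. By Lemma 1.1 and rescaling, there is a family $v$ with $\langle v,v\rangle\le-1$, localized in a ball of radius $O(h^\delta)$ close to $e$.

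Using a complement of $\mathfrak g^e$, we find at least $ch^{-k\delta}$ elements $g$, in a fixed compact set, which move this ball to pairwise disjoint sets. By (C1) and (C3), the vectors $\pi(g)v$ are orthogonal modulo $O(h^\infty)$. By (C4), their components on $K$-types of norm greater than $h^{-1-\varepsilon}$ are negligible. After these components are removed, the Gram matrix is still negative definite.

So $n^-(h^{-1-\varepsilon})\ge ch^{-k\delta}$. Let $\delta\to1/2$ and $\varepsilon\to0$. ∎

## 4. From negative vectors to exponents.

**Proposition 4.1:** *Let $G\cdot e$ be an open orbit of $\Sigma^-$, and let $H\in\mathfrak q$ be hyperbolic and nonzero. There is $z$ such that $e\in WF(J_z)$ and $\operatorname{Re}z\le w(e,H)$.*

**Proof:** Put $w=w(e,H)$ and suppose the contrary. Then Lemma 2.1 applies with $R=w+\varepsilon$ for some $\varepsilon>0$. Let $a=\exp(-TH)$. We shall choose $T$ large, and then $\varrho>0$ small. The constant $C_0$ below depends on neither.

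*One step.* Take a basis of eigenvectors of $\operatorname{ad}H$ which contains a basis of $[\mathfrak g,e]$. Let $Q$ be the cube $[-1,1]^{\dim\mathfrak g}$ in this basis, and put $Q_T=Q\cap\operatorname{Ad}(a)^{-1}Q$.

Choose a finite lattice partition $\sum\theta_i^2=1$ near $e+\varrho Q$, formed of affine images of one fixed function, each supported in a translate of $(\varrho/10)Q_T$. For small $\varrho$, the set $\Sigma^-\cap(e+2\varrho Q)$ lies in $G\cdot e$, and within $O(\varrho^2)$ of $e+[\mathfrak g,e]$. The weights of $H$ on $[\mathfrak g,e]$ are symmetric about $0$. Hence at most $C_0e^{2Tw}$ of the supports meet $\Sigma^-$.

For each of these supports, choose $g_i=\exp O(\varrho)$ sending one of its points to $e$. For small $\varrho$, the element $ag_i$ sends the whole support into $e+(\varrho/2)Q$. Put
$$\mathcal T_i=\pi(ag_i)\operatorname{Op}(\tilde\theta_i).$$
The other pieces are positive. So, for $v$ localized in $e+\varrho Q$, Lemma 1.1 gives
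$$\sum_i\langle\mathcal T_iv,\mathcal T_iv\rangle\le\langle v,v\rangle+O(h^\infty).\tag{4}$$
Each $\mathcal T_iv$ is again localized in $e+\varrho Q$, up to a negligible error.

*Iteration.* Start with $v_0$ localized in $e+\varrho Q$ and satisfying $\langle v_0,v_0\rangle\le-1$. Apply (4) $k=\lfloor L\log(1/h)\rfloor$ times, with $L$ fixed. Only finitely many symbols occur. The number of words in the $\mathcal T_i$ and their norms are polynomially bounded in $1/h$, so the total error is $O(h^\infty)$. Some $v_k=\mathcal T_{i_k}\cdots\mathcal T_{i_1}v_0$ therefore satisfies
$$|\langle v_k,v_k\rangle|\ge\tfrac12C_0^{-k}e^{-2kTw}.\tag{5}$$

*Upper bound.* By (C4), $v_k$ is, up to a negligible error, an integral of vectors $\pi(ab_k\cdots ab_1)v_0$, with $b_j=\exp O(\varrho)$, against a measure of mass at most $C_0^k$. Each such product has the form
$$n\,m\,a^k\,\bar n,$$
where $n\in N$ and $\bar n\in\bar N$ are of size $O(\varrho)$, and $m$ is a product of $k$ elements of $M$ of size $O(\varrho)$.

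This follows by induction. Factor $b_{k+1}n$ in $NM\bar N$, move the $N$-factor to the left through $a$, and move the $\bar N$-factor to the right through $ma^k$. Both moves are contractions, and the corrections to $\bar n$ decrease geometrically.

For small $\varrho$, the families $\pi(\bar n)v_0$ are localized in the neighbourhood of Lemma 2.1. Thus
$$|\langle v_k,v\rangle|\le\big(h^{-A}C_0^{2k}e^{-kT(w+\varepsilon)}+O(h^\infty)\big)\|v\|_s .$$
This bounds a negative Sobolev norm of $v_k$. As $v_k$ is localized, (C4) then bounds $\|v_k\|_s$, and
$$|\langle v_k,v_k\rangle|\le h^{-A'}C_0^{4k}e^{-2kT(w+\varepsilon)}+O(h^\infty),$$
with $A'$ independent of $L$. Choose $T$ so that $2T\varepsilon>1+5\log C_0$, then $\varrho$, and finally $L>A'$. This contradicts (5). ∎

## 5. From positivity to inequalities.

**5.1.** In Sections 5 and 6 we fix the following data:

- a real triple $(e,h_e,f)$, and an abelian space $\mathfrak a\subset\mathfrak q$ of hyperbolic elements;
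- an element $H_0\in\mathfrak a$ with the same centralizer $\mathfrak m$ as $\mathfrak a$, which defines $\mathfrak n$, $\mathfrak p=\mathfrak m\oplus\mathfrak n$ and $J$;
- a character $z\in\mathfrak a_{\mathbb C}^*$ whose generalized eigenspace in $J$ has $e$ in its set $WF$.

Define a linear form on $\mathfrak a$ by
$$\lambda(H)=\tfrac12\operatorname{tr}(\operatorname{ad}H\mid[\mathfrak n,e])-\operatorname{Re}z(H).$$

Put $\delta=2/5$. For a moderate family $v$, let $\operatorname{val}(v)$ be the supremum of the numbers $m$ such that $\|\operatorname{Op}(\varphi)v\|=O(h^m)$ for every bump $\varphi$ of radius $h^\delta$ centred at $e$.

**Lemma 5.1:** *There is a moderate family $\ell$ of $N$-invariant distribution vectors such that $\operatorname{val}(\ell)<\infty$ and $\langle\pi(H)v,\ell\rangle=z(H)\langle v,\ell\rangle$ for $H\in\mathfrak a$, $v\in V$.*

**Proof:** Let $\sigma$ be the largest quotient of $J$ on which $\mathfrak a$ acts by $z$. The generalized eigenspace is filtered by quotients of sums of copies of $\sigma$, so $e\in WF(\sigma)$.

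Take $y=\operatorname{Op}^M(b)y'$ as in Lemma 1.2, and a functional of norm one on $\sigma$ with value $\|y\|$ at $y$. Its pull-back to $V$ is $\langle\cdot,\ell\rangle$, and is bounded for some $\|\cdot\|_s$. Lift $y'$ to $v\in V$ with $\|v\|_{s+1}$ polynomially bounded. Then
$$|\langle\operatorname{Op}^M(b)v,\ell\rangle|\ge h^A.\tag{6}$$

We modify $v$ twice, preserving (6) up to a change of $A$. First apply (C5) with parameter $h^L$, for $L$ large. This gives $\|v\|_{s+k}=O(h^{-A'-Lk})$ for all $k$. Then apply $\exp(-L'\log(1/h)H_0)$, with $L'$ much larger than $L$. All $\bar{\mathfrak n}$-derivatives of $v$ are now $O(h^{-A''})$ in $\|\cdot\|_s$, with $A''$ independent of their order.

Let $b'$ and $b''$ be bumps of radius $h^\delta$ on $\mathfrak n^*$ and $\bar{\mathfrak n}^*$, equal to $1$ near $0$. Taylor's formula gives $\|\operatorname{Op}^{\bar N}(b'')v-v\|_s=O(h^\infty)$. Since $\ell$ is $N$-invariant, we may replace $\operatorname{Op}^M(b)$ in (6) by
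$$\operatorname{Op}^M(b)\operatorname{Op}^N(b')\operatorname{Op}^{\bar N}(b'').$$
By (C2), this product has a symbol supported within $O(h^\delta)$ of $e$. Hence $\operatorname{val}(\ell)<\infty$. ∎

**5.2.** Fix such an $\ell$. Its microsupport is invariant under $N$ and $\exp\mathfrak a$. Since $\mathfrak n\ell=0$, it lies in $\mathfrak n^\perp=\mathfrak p$. Put
$$\mathfrak v=[\mathfrak n,f],\qquad\mathfrak s=\bar{\mathfrak n}\oplus\mathfrak m\oplus\mathfrak n^f,\qquad\Phi(X,s)=\operatorname{Ad}(\exp X)(e+s).$$
The map $\Phi:\mathfrak v\times\mathfrak s\to\mathfrak g$ is $\mathfrak a$-equivariant. It is a chart on a product $\mathfrak v_0\times\mathfrak s_0$ of small balls, for Euclidean norms in which the weight spaces are orthogonal. In this chart, $MS(\ell)$ is $\mathfrak v_0\times Y$, where
$$Y=\{s\in\mathfrak s_0:e+s\in MS(\ell)\}\subset\mathfrak m\oplus\mathfrak n^f,\qquad 0\in Y.$$

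**Lemma 5.2:** *If $\mathfrak s_0$ is small, $s\in Y$ and $e+s\in G\cdot e$, then $s\in\mathfrak m$.*

**Proof:** Near $e$, the orbit is a graph over $[\mathfrak g,e]$ with values in $\mathfrak g^f$. Its points in $\mathfrak p$ lie over $[\mathfrak p,e]$, hence in a submanifold of dimension $\dim[\mathfrak p,e]$. This submanifold contains $\Phi(\mathfrak v\times(M\cdot e-e))$ near $e$, which has the same dimension. So the two coincide near $e$. ∎

**5.3.** For $H\in\mathfrak a$, write $s=s_-+s_0+s_+$ according to the sign of $\operatorname{ad}H$.

**Proposition 5.3:** *Suppose that $s_-=0$ on $Y$, and let $y\in Y$ be fixed by $H$.*

*a) If $e+y\notin\Sigma^-$, then $\lambda(H)\le0$.*

*b) Suppose that $\lambda(H)=0$, and that $e+s\notin\Sigma^-$ for all $s\in Y$ near $y$ with $s_+\ne0$. Then $s_+=0$ on $Y$ near $y$.*

**Proof:** Put $\omega(b)=\langle\operatorname{Op}(b)\ell,\ell\rangle$. Let $D_X$ be the vector field $\xi\mapsto[X,\xi]$. Modulo $O(h^\infty)$, equivariance gives
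$$\omega(D_Xb)=0\quad(X\in\mathfrak n),\qquad\omega(D_Hb)=-2\operatorname{Re}z(H)\,\omega(b).\tag{7}$$

*Reduction to $\mathfrak s$.* Let $j>0$ be the Jacobian of $\Phi$; it is $\mathfrak a$-invariant. The coordinate fields $\partial_i$ along $\mathfrak v$ are combinations, with smooth coefficients, of the divergence-free fields $D_X$, $X\in\mathfrak n$. So (7) gives $\omega(j^{-1}\partial_ib)=O(h^\infty)$ for $b$ supported in the chart.

Consequently, for real $\beta\in C_c^\infty(\mathfrak v_0)$ with $\int\beta^2=1$, the functional
$$S(\psi)=\omega\big(j^{-1}\beta(X)^2\psi(s)\big)$$
is independent of $\beta$ modulo $O(h^\infty)$. Since $\int D_H(\beta^2)=-\operatorname{tr}(\operatorname{ad}H\mid\mathfrak v)$, the second identity of (7) becomes
$$S(-D_H\psi)+2\lambda(H)S(\psi)=O(h^\infty).\tag{8}$$

*Positivity.* Let $U\subset\mathfrak s_0$ be open, with $e+(Y\cap U)$ disjoint from $\Sigma^-$. Let $\varphi$ be real and supported in $\mathfrak v_0\times U$, and put
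$$q(\varphi)=\langle\operatorname{Op}(\varphi)\ell,\operatorname{Op}(\varphi)\ell\rangle.$$
Multiplying $\varphi$ by a cut-off equal to $1$ near $MS(\ell)\cap\operatorname{supp}\varphi$ changes $\operatorname{Op}(\varphi)\ell$ negligibly. So we may treat $\varphi$ as supported outside $\Sigma^-$. For $b\in S_0$ supported in $\{\varphi\neq0\}$, we then have
$$q(\varphi)\ge-O(h^\infty),\qquad|\omega(b)|\le Cq(\varphi)+O(h^\infty).\tag{9}$$
For the second inequality, take $b$ real and solve $b=\varphi\star c\star\varphi$ asymptotically. For $C$ large, $C\pm c$ has a real $\star$-square root $c_\pm$ near $\operatorname{supp}\varphi$. Apply positivity to $\operatorname{Op}(c_\pm\star\varphi)\ell$.

Say that $\omega$ has *order $p$ on $U$* if $\omega(b)=O(h^p)$ for all $b\in S_0$ supported in $\mathfrak v_0\times U$. This holds for some $p$, because $\ell$ is moderate. If it holds for $p$, then for real $\psi$ supported in $U$ and every $\beta$, (C1) gives
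$$S(\psi^2)=q(j^{-1/2}\beta\psi)+O(h^{p+1}).$$
By (9), we conclude that
$$\begin{gathered}S(\psi^2)\ge-O(h^{p+1}),\\ S(\psi^2)=O(h^{p+1})\ \Longrightarrow\ \omega\text{ has order }p+1\text{ on }\{\psi\ne0\}.\end{gathered}\tag{10}$$

If $\omega$ has every order on $U$, then $Y\cap U=\emptyset$. Indeed, take $\varphi$ as above, supported outside $\Sigma^-$. The Cauchy–Schwarz inequality shows that $\langle\operatorname{Op}(\varphi)\ell,\operatorname{Op}(\varphi)u\rangle=O(h^\infty)\|u\|$. By nondegeneracy, $\operatorname{Op}(\varphi)^2\ell$ is negligible.

*Conclusion.* Work in a small product neighbourhood of $y$. Take
$$\psi_1=\psi_-(s_-)\,\psi_0(s_0)\,g(|s_+|^2),$$
where $\psi_-$ and $g$ equal $1$ near $0$, and $-(g^2)'$ is the square of a smooth function. Since $D_H|s_+|^2>0$ for $s_+\neq0$, we have $-D_H(\psi_1^2)=\psi_2^2$ near $Y$, with $\psi_2$ smooth and supported in $\{s_+\ne0\}$. Then (8) reads
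$$S(\psi_2^2)+2\lambda(H)S(\psi_1^2)=O(h^\infty).$$

In case a), let $U$ be the whole neighbourhood, and suppose that $\lambda(H)>0$. If $\omega$ has order $p$ on $U$, then (10) gives order $p+1$ on $\{\psi_1\ne0\}$. These sets cover $Y\cap U$, and $\omega$ has every order off $Y$. By induction, $Y\cap U=\emptyset$, which contradicts $y\in Y$.

In case b), remove $\{s_+=0\}$ from $U$. Now $S(\psi_2^2)=O(h^\infty)$, and the sets $\{\psi_2\neq0\}$ cover $Y\cap U$. The same induction gives $Y\cap U=\emptyset$. ∎

## 6. A Mautner phenomenon on the slice.

No positivity is assumed in this section.

**Proposition 6.1:** *If $H\in\mathfrak a$ fixes $Y$ pointwise near $0$, then $H$ is inert.*

We first prove two lemmas under this hypothesis. For $s\in\mathfrak s$, put $s'=s_-+s_+$.

**Lemma 6.2:** *Let $\eta<1/2$. Near $e$, the family $\operatorname{Op}(b)\ell$ is negligible for every symbol $b$ supported in $\{\Phi(X,s):|s'|\ge h^\eta\}$.*

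**Proof:** The assertion holds if $h^\eta$ is replaced by a small constant. Fix $\eta<\delta''<1/2$, and take $c>0$ small compared with $\delta''-\eta$ and $1/2-\delta''$. It suffices to pass from a threshold $\varrho\ge h^\eta$ to the threshold $h^c\varrho$, and to repeat this finitely often.

By (C1), it is enough to treat a bump of radius $h^{\delta''}$ centred at $\Phi(X,s)$, with $h^c\varrho\le|s'|\le3\varrho$. Move it by $\exp(-X)$. Then move it by $\exp(tH)$, where $|t|\le Cc\log(1/h)$ is chosen so that $|s'|$ becomes $3\varrho$.

The new support has diameter $O(h^{\delta''-C'c})=o(\varrho)$, so it lies in the region already treated. Both moves multiply $\ell$ by scalars which are polynomially bounded above and below. We conclude by (C3). ∎

Let $U_\hbar$ act on moderate families by $X\mapsto\widehat X$ and $\hbar\mapsto(h/i)^{1/2}$. By (C1) and (C4), elements of $\mathfrak M$ raise $\operatorname{val}$ by at least $\delta$. So $U_\hbar^\wedge$ acts on the separated completion of the space of moderate families with respect to $\operatorname{val}$. The image of $\ell$ in this completion is nonzero.

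**Lemma 6.3:** *There is $j_0$ such that $\Theta\ell=0$ for every $\Theta\in\mathcal W_\hbar^\wedge$ of $H$-weight $j$ with $|j|>j_0$.*

**Proof:** Suppose that $m=\operatorname{val}(\Theta\ell)$ is finite. Approximate $\Theta$, modulo a high power of $\mathfrak M$, by $\widetilde\Theta\in U_\hbar$ of the same weight, and put $u=\widetilde\Theta\ell$. Then $\operatorname{val}(u)=m$ and $\operatorname{val}(u-\Theta\ell)>m+1$. Lemma 6.2 also holds for $u$, and
$$\pi(H)u=\big(j-\overline{z(H)}\big)u.$$

Let $X\in\mathfrak v$ be a weight vector. The element $\iota(X)$ has positive $H_0$-weight. So it lies in the closure of $U_\hbar\mathfrak n$, and $\iota(X)-X\in\mathfrak M^2$. It kills $\ell$ and commutes with $\Theta$. Therefore $\operatorname{val}(\widehat Xu)\ge m+2\delta$. Integration gives, uniformly for $X\in\mathfrak v$ of size $O(h^\delta)$,
$$\operatorname{val}\big(\pi(\exp X)u-u\big)\ge m+3\delta-1=m+\tfrac15 .\tag{11}$$

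Put $\delta'=\delta+1/(20\dim\mathfrak g)$, so that $2\delta'-\delta<1/2$. Cut a bump of radius $h^\delta$ at $e$ into $O(h^{-1/20})$ bumps $\theta$ of radius $h^{\delta'}$. By Lemma 6.2, we need only consider those within $O(h^{\delta'})$ of a point $\Phi(X,s)$ with $s'=0$ and $|X|,|s|=O(h^\delta)$.

For such a bump, put $\theta'=\theta\circ\operatorname{Ad}\exp X$. It is centred at the $H$-fixed point $e+s$. By (11) and (C3), for every $\varepsilon>0$,
$$\|\operatorname{Op}(\theta)u\|\le C\|\operatorname{Op}(\theta')u\|+O(h^{m+1/5-\varepsilon}).$$

Take $a=\exp(tH)$, with $tj<0$ and $|t|=c\log(1/h)$. Here $c>0$ is fixed so that $\|\operatorname{Ad}a^{\pm1}\|\le h^{\delta-\delta'}$. Modulo a negligible family,
$$\operatorname{Op}(\theta')u=e^{t(j-\overline{z(H)})}\,\pi(a)^{-1}\operatorname{Op}(\theta'\circ\operatorname{Ad}a^{-1})u .$$
The last symbol is supported within $O(h^\delta)$ of $e$, and its kernel has bounded mass. So the right side is $O(h^{m+c(|j|-C)-\varepsilon})$, where $c$ and $C$ do not depend on $\Theta$.

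Choose $j_0$ with $c(j_0-C)\ge1/5$. Adding the pieces gives $m\ge m+\frac15-\frac1{20}$, a contradiction. ∎

**Proof of Proposition 6.1:** Let $\mathcal I\subset\mathcal W$ be the ideal generated by $I_\dagger$ and all elements of $H$-weight $j$ with $|j|>2j_0$. By Lemma 6.3, its Rees ideal kills $\mathcal W_\hbar^\wedge\ell$; here we use that $\hbar$ acts invertibly. By (2), $\operatorname{val}(\pi(x)\ell)=\infty$ for all $x\in\mathcal I^\dagger$. Also $\mathcal I^\dagger\supset I$.

Suppose that this inclusion is strict. Choose a finite-dimensional $G$-stable subspace $E\subset\mathcal I^\dagger$, not contained in $I$, with basis $(x_i)$. The morphism $V\to\operatorname{Hom}(E,V)$ is injective, hence a closed embedding. So $\|v\|\le C\sum\|\pi(x_i)v\|_s$ for some $s$.

If $\varphi$ is a bump of radius $h^\delta$ at $e$, the $G$-stability of $E$ gives
$$\pi(x_i)\operatorname{Op}(\varphi)\equiv\sum_k\operatorname{Op}(b_{ik})\pi(x_k),\qquad\operatorname{supp}b_{ik}\subset\operatorname{supp}\varphi .$$
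Hence $\operatorname{Op}(\varphi)\ell$ is negligible for every such $\varphi$. This contradicts Lemma 5.1.

Thus $\mathcal I^\dagger=I$. By Lemma 2.2, the variety of $\mathcal I$ contains a component of $Z_e$. But $\operatorname{gr}\mathcal I$ contains a power of each coordinate of nonzero $H$-weight, so this variety is fixed pointwise by $H$. ∎

## 7. The unitary representations associated with an orbit.

**7.1.** We begin with the necessary condition.

**Theorem 7.1:** *If $\pi$ is unitary, then (E) holds. If equality holds for a pair $(H,\sigma)$, then $H$ is inert at the points of $WF(\sigma)\cap\mathcal O_\sigma$.*

**Proof:** By (1), we may choose $e\in WF(\sigma)\cap\mathcal O_\sigma$, and a triple in $\mathfrak m$. Apply Section 5 with $\mathfrak a=\mathbb RH$ and $H_0=H$. Since $\Sigma^-=\emptyset$, Proposition 5.3 a) at $y=0$ gives $\lambda(H)\le0$, which is (E). If $\lambda(H)=0$, apply Proposition 5.3 b) and Proposition 6.1. ∎

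**Theorem 7.2:** *Let $G\cdot e$ be an open orbit of $\Sigma^-$. Then $r(e)\le1$. If $r(e)=1$, then (E) fails.*

**Proof:** Suppose that $r(e)\ge1$. Choose $\mathfrak a$ of dimension $r(e)$ as in Definition 2.1, and a generic $H_0\in\mathfrak a$. Proposition 4.1 provides data as in 5.1 with $\lambda(H_0)\ge0$. Take $\mathfrak s_0$ small. By Lemma 5.2,
$$s\in Y,\ s\notin\mathfrak m\quad\Longrightarrow\quad e+s\notin\Sigma^- .\tag{12}$$

If $\lambda(H_0)=0$, then (12), Proposition 5.3 b) and Proposition 6.1 show that $H_0$ is inert. This is excluded, so $\lambda(H_0)>0$. Some irreducible subquotient $\sigma$ of $J$ with character $z$ has $e\in WF(\sigma)\subset\overline{\mathcal O_\sigma}$. For $x\in\mathcal O_\sigma$ we obtain
$$\operatorname{Re}z(H_0)<w(e,H_0)\le w(x,H_0).$$
So (E) fails.

Now suppose that $\dim\mathfrak a\ge2$. Let $\mathcal C\subset\mathfrak a^*$ be the convex cone generated by the nonzero weights occurring in points of $Y$. These weights are positive on $H_0$. They span $\mathfrak a^*$, since otherwise Proposition 6.1 would give a nonzero inert element.

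The dual cone is therefore generated by its extreme rays, and it contains $H_0$. Some $H$ on an extreme ray satisfies $\lambda(H)>0$. This $H$ vanishes on a facet of $\mathcal C$. The facet is nonzero because $\dim\mathfrak a\geq2$, so it contains a weight $\alpha\neq0$ occurring in some $y'\in Y$. Put
$$y=\lim_{t\to+\infty}e^{-t\operatorname{ad}H}y'.$$
Then $y$ lies in $Y$, is fixed by $H$, and has a nonzero $\alpha$-component. By (12), $e+y\notin\Sigma^-$. Proposition 5.3 a) gives $\lambda(H)\le0$, a contradiction. ∎

We can now state the criterion.

**Theorem 7.3:** *Let $\pi$ be an irreducible Hermitian representation associated with $\mathcal O$. The following are equivalent:*

*(i) $\pi$ is unitary;*

*(ii) the form is positive at every $e\in\overline{\mathcal O}\cap\mathfrak g$ with $r(e)\le1$;*

*(iii) the form is positive at every $e\in\overline{\mathcal O}\cap\mathfrak g$ with $r(e)=0$, and (E) holds.*

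*If $r\ge1$ at all real points of $\overline{\mathcal O}\setminus\mathcal O$, then $\pi$ is unitary if and only if (S) and (E) hold. If $r\ge2$ at all these points, then $\pi$ is unitary if and only if (S) holds.*

**Proof:** Unitarity implies all the other conditions, by Theorem 7.1. If $\pi$ is not unitary, then $\Sigma^-$ is nonempty and has an open orbit. Theorem 7.2 shows that (ii) and (iii) fail. Under (S), this open orbit lies in the boundary of $\mathcal O$, by Proposition 3.1. This gives the last two assertions. ∎

**7.2.** The rank hypotheses can be checked with the following lemma.

**Lemma 7.4:** *a) If $e$ lies in the centralizer $\mathfrak m$ of a hyperbolic element and $\mathfrak m_{\mathbb C}\cap\mathcal O=\emptyset$, then $r(e)\ge1$.*

*b) Suppose that $\overline{\mathcal O}$ is normal. Let $\mathfrak q_1$ be a simple ideal of $\mathfrak q$, and suppose that $e+e_1\in\overline{\mathcal O}$ for some nonzero $e_1\in(\mathfrak q_1)_{\mathbb C}$. Then $r(e)\ge\operatorname{rank}_{\mathbb R}\mathfrak q_1$.*

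**Proof:** For a), take the triple in $\mathfrak m$, and note that every component of $Z_e$ meets $\mathcal O$. In b), $Z_e$ is normal and contracts to $e$, so it is irreducible. The kernel of the action of $\mathfrak q_1$ on it is a proper ideal, hence zero. ∎

**Theorem 7.5:** *A. Unitarity of $\pi$ is equivalent to (S) and (E) in the following cases:*

1. *$\mathfrak g=\mathfrak{sl}_n(\mathbb R)$ or $\mathfrak{sl}_n(\mathbb C)$, and $\mathcal O$ is arbitrary.*
2. *$G$ is complex, and every nilpotent element of $\mathfrak g$ in the boundary of $\mathcal O$ is principal in a Levi subalgebra. This includes all spherical $\mathcal O$.*
3. *$\mathfrak g=\mathfrak{sp}_{2n}(\mathbb R)$ or $\mathfrak{su}(p,q)$, and $\mathcal O$ is spherical.*

*B. Unitarity of $\pi$ is equivalent to (S) alone in the following cases:*

4. *$\mathcal O$ consists of the matrices of square zero and rank $k$, and $\mathfrak g$ is $\mathfrak{sl}_n(\mathbb R)$ with $2k<n$, or $\mathfrak{sp}_{2n}(\mathbb R)$ with $k<n$, or $\mathfrak{su}(p,q)$ with $k<\min(p,q)$.*
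5. *$\mathfrak g$ is simple of real rank at least $2$, and $0$ is the only real point of the boundary of $\mathcal O$.*

**Proof:** In cases 1 and 2, a real boundary point $e$ is principal in a real Levi subalgebra $\mathfrak m$. All nilpotent elements of $\mathfrak m_{\mathbb C}$ lie in the closure of the complex orbit of $e$, so Lemma 7.4 a) applies. Orbits in the closure of a spherical orbit are spherical, and are represented by sums of root vectors for orthogonal simple roots [Pa]. They are therefore principal in Levi subalgebras.

In types $A$ and $C$, the spherical orbits are those of square zero [Pa], and their closures are normal [KP]. A real boundary point has rank $j\le k-1$. Its reductive centralizer has the ideal
$$\mathfrak{sl}_{n-2j}(\mathbb R),\qquad\mathfrak{sp}_{2n-2j}(\mathbb R)\qquad\text{or}\qquad\mathfrak{su}(p-j,q-j).$$
Apply Lemma 7.4 b), with $e_1$ nilpotent of rank one. We obtain
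$$r(e)\ge n-2k+1,\qquad r(e)\ge n-k+1\qquad\text{or}\qquad r(e)\ge\min(p,q)-k+1.$$
In the last case $k\le\min(p,q)$, because $\mathcal O$ has real points by (1). This proves cases 3 and 4.

In case 5, $Z_0=\overline{\mathcal O}$ is irreducible and $\mathfrak g$ acts faithfully on it. So $r(0)$ is the real rank of $\mathfrak g$. ∎

Case 4 contains all the orbits studied in [Sa], except the maximal ones for even $n$. Those fall under case 1.

**Remark 7.1:** In case 1, let $\mathbb F$ be the base field. Take a parabolic subgroup with two blocks, and let $H$ act by $1$ on $\mathfrak n$. Let $(a_i)$ and $(b_i)$ be the transposes of the two partitions defining $\mathcal O_\sigma$. The corresponding inequality of (E) reads
$$\operatorname{Re}z_\sigma-\tfrac12\dim_{\mathbb R}\mathfrak n\ \ge\ -\tfrac12[\mathbb F:\mathbb R]\sum_ia_ib_i .$$

**Remark 7.2:** Suppose that $\pi$ has real infinitesimal character. The equality of Hodge and signature characters in [DV] identifies the positive and negative parts of the form, as $K$-modules, with complementary summands of the associated graded module. If the associated cycle is one orbit with multiplicity one, one summand has smaller dimension, and (S) holds for one choice of sign. When $r\geq2$ on the real boundary of $\mathcal O$, every such Hermitian representation is therefore unitarizable.
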